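\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemme}[theo]{Lemma}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\un}{\mathbf 1}
\newcommand{\HH}{\mathcal H_1}
\newcommand{\CG}{\mathcal G}
\newcommand{\CR}{\mathcal R}
\newcommand{\fin}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf Ergodic series and averages with deterministic weights in $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Math. classification: 37A30, 42B20, 11L15.

\section{Introduction.}

We investigate what becomes of ergodic theorems with deterministic weights when the function is only integrable. Let $\theta=(\theta(k);k\ge1)$ be a bounded sequence and $u=(u_k;k\ge1)$ a sequence of distinct integers. We consider the averages and the series
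$$
A_Nf=\frac1N\sum_{k=1}^N\theta(k)\,f\circ T^{u_k},
\qquad
H_Nf=\sum_{k=1}^N\frac{\theta(k)}k\,f\circ T^{u_k}.
$$
Here $(X,\mathcal B,\mu,T)$ is a {\it dynamical system}: $T$ preserves the probability $\mu$, and is invertible if some $u_k$ is negative. We call the system {\it aperiodic ergodic} if $T$ is invertible and ergodic and the space is standard and non-atomic. We write $e(x)=\exp(2i\pi x)$.

For increasing $u$, Durand and Schneider \cite{DS} obtained the almost everywhere convergence of $A_Nf$ to $0$ for $f\in L^p$, $p>1$, under the condition
$$
S_N(\theta,u):=\sup_{\alpha\in\RR}\Big|\sum_{k=1}^N\theta(k)e(\alpha u_k)\Big|=O(N^\delta)
\quad\hbox{for some }\delta<1 .
\leqno{(\HH)}
$$
They reach $L^1$ only when the unweighted averages along $u$ already converge for all integrable functions. They also point out that they have no weight satisfying $\HH$ along the squares. Such weights, for instance the Thue--Morse sequence, have since been found \cite{EK,FK}, but their exponents $\delta$ were not determined. For ergodic series in $L^p$, $p>1$, see \cite{CL}.

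The behaviour of the averages in $L^1$ depends finely on $u$. Rosenblatt and Wierdl \cite{RW} conjectured that the unweighted averages diverge for some $f\in L^1$ whenever the gaps $u_{k+1}-u_k$ tend to infinity. This is true for the squares (Buczolich and Mauldin \cite{BM}) and for higher powers (LaVictoire \cite{LV}), and it is open for general polynomials. The conjecture itself is false \cite{Bu}. It fails for $u_k=\lfloor k^c\rfloor$ with $c$ close to $1$ \cite{UZ}, and for other deterministic and random sequences \cite{Ch,BCK}.

Much less is known about the series. The basic example is the Hilbert transform along a polynomial $P\in\ZZ[x]$,
$$
H_Pf(x)=\sum_{n\neq0}\frac{f(x+P(n))}n ,\qquad x\in\ZZ .
$$
It is bounded on $\ell^2$ \cite{AO}, on $\ell^p$ for $3/2<p<3$ \cite{SW}, and in fact for $1<p<\infty$ \cite{IW}. The corresponding ergodic series converges almost everywhere for $f\in L^p$, $p>1$ \cite{MST}. For $p=1$ the linear case is Cotlar's theorem \cite{Co}. We know of no earlier result for $p=1$ in higher degree. Along $\lfloor n^c\rfloor$ with $c$ close to $1$, Paluszy\'nski and Zienkiewicz \cite{PZ} proved weak type $(1,1)$ bounds for transforms truncated to the scales between a fixed power of $M$ and $M$.

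Our main result says that for the series the picture of Rosenblatt and Wierdl is essentially the right one, and that no choice of signs changes it. Put
$$
r_N(t)=\#\{(a,b)\ ;\ 1\le a,b\le N,\ u_a-u_b=t\}.
$$
We use two sparseness conditions:
$$
r_N(t)=o(N)\quad\hbox{for each }t\ne0,
\leqno{(\CG)}
$$
$$
\max_{t\ne0}r_N(t)=o(N/\log N).
\leqno{(\CR)}
$$
The first holds for every increasing sequence whose gaps tend to infinity. An operator $H$ is of {\it weak type} $(1,1)$ on $\ZZ$ if $\lambda\,\#\{|Hf|\ge\lambda\}\le C\|f\|_1$ for all $\lambda>0$ and all finitely supported $f$.

\begin{theo}\label{series}
Let $u$ be a sequence of distinct integers and let $0<\inf|\theta|\le\sup|\theta|<\infty$. Assume either Condition $\CR$, or Conditions $\CG$ and $\HH$. Then the operator
$$
Hf(x)=\sum_{k\ge1}\frac{\theta(k)}k\,f(x+u_k)
$$
is not of weak type $(1,1)$ on $\ZZ$. In every aperiodic ergodic system there is $f\in L^1(\mu)$ such that
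$$
\mu\Big\{x\in X\ ;\ \sup_N|H_Nf(x)|=+\infty\Big\}=1 .
$$
\end{theo}

This settles the case $p=1$ for all polynomials and all Piatetski-Shapiro sequences.

\begin{coro}\label{radon}
Let $P\in\ZZ[x]$ have degree at least $2$. Then $H_P$ is of weak type $(1,1)$ if and only if $P(b-x)=P(x)$ for some integer $b$, in which case its kernel is summable. For any other $P$, in every aperiodic ergodic system there is $f\in L^1(\mu)$ with
$$
\sup_N\Big|\sum_{0<|n|\le N}\frac{f(T^{P(n)}x)}n\Big|=+\infty\quad\hbox{almost everywhere.}
$$
Both negative statements remain true when $P(n)$ is replaced by ${\rm sgn}(n)\lfloor|n|^c\rfloor$, for any $c>1$.
\end{coro}

Thus along $\lfloor n^c\rfloor$, with $c$ close to $1$, Birkhoff's theorem holds in $L^1$ and Cotlar's theorem does not.

For the averages, on the contrary, a weight can help, even along the squares. The {\it paperfolding sequence} is the automatic sequence of signs defined by $\theta(2^jm)=(-1)^{(m-1)/2}$ for $m$ odd. It answers the question of \cite{DS} with the best possible bound, since Parseval's identity gives $S_N\ge\sqrt N$ for any signs.

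\begin{theo}\label{pliage}
Let $\theta$ be the paperfolding sequence and $u_k=k^2$. Then $S_N(\theta,u)=O(\sqrt N)$. For every dynamical system, every $f\in L^1(\mu)$ and every lacunary sequence $(N_j)$ we have, almost everywhere,
$$
\sum_{N\ge1}\frac{|A_Nf|^2}N<\infty\qquad\hbox{and}\qquad\lim_{j\to+\infty}A_{N_j}f=0 .
$$
\end{theo}

In particular, for almost every $x$, $A_Nf(x)$ tends to $0$ along a set of integers $N$ of density one. We have not been able to prove that the whole sequence converges. Without weights, convergence in $L^1$ fails along every fixed subsequence \cite{LV}. Buczolich and Eisner \cite{BE} showed that the averages also diverge with the weights $e(\beta P(k))$, for rational $\beta$ and for a residual set of $\beta$.

Periodic weights can be classified completely. For periodic $\theta$ and rational $r$, let $G_\theta(r)$ be the mean value of the periodic sequence $\theta(k)e(rk^2)$.

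\begin{theo}\label{periodique}
Let $\theta$ be periodic and $u_k=k^2$. The following are equivalent.

\smallskip
{\rm (i)} $G_\theta(r)=0$ for every rational $r$.

{\rm (ii)} Condition $\HH$ holds.

{\rm (iii)} $S_N(\theta,u)=O(\sqrt N)$.

{\rm (iv)} In every dynamical system, $(A_{2^j}f)$ converges almost everywhere for all $f\in L^1(\mu)$.

\smallskip\noindent
They hold when $\theta$, extended periodically to $\ZZ$, is odd. When they fail, every aperiodic ergodic system carries a function $f\in L^1(\mu)$ with $\sup_j|A_{2^j}f|=+\infty$ almost everywhere.
\end{theo}

The rest of the paper has three sections. Section 2 contains the proofs of Theorem \ref{series} and Corollary \ref{radon}, followed by comments on the hypotheses. In Section 3 we estimate the exponential sums and prove Theorem \ref{pliage}. Section 4 completes the proof of Theorem \ref{periodique}; for $\theta=1$ it gives a short proof of the theorem of Buczolich and Mauldin.

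\section{Divergence of weighted ergodic series in $L^1$}

As in \cite{BM}, we exploit the fact that a sum of $J$ independent variables with tail $1/\lambda$ has size $J\log J$. The image of a point mass under $H$ has such a tail. To obtain $J$ independent copies on one set, all with the same sign, we work on the sumset of $J$ initial segments of $u$ of very different lengths. The $j$-th copy is produced by a function carried by the sum of the other $J-1$ segments.

\subsection{Two lemmas}

The first lemma is the usual passage from $\ZZ$ to dynamical systems.

\begin{lemme}\label{transfert}
Let $(K_N)$ be finitely supported functions on $\ZZ$. Suppose that the operator $f\mapsto\sup_N|\sum_sK_N(s)f(\cdot+s)|$ is not of weak type $(1,1)$ on $\ZZ$. Then in every aperiodic ergodic system there is $f\in L^1(\mu)$ with $\sup_N|\sum_sK_N(s)f\circ T^s|=+\infty$ almost everywhere.
\end{lemme}
{\bf Proof.} Let $C>0$. There are a finitely supported $f$, an integer $N_0$ and a finite set $E$ with $\#E>C\|f\|_1$ such that the supremum over $N\le N_0$ exceeds $1$ on $E$. Choose $n$ so that $[-n,n]$ contains $E$, the support of $f$, and the sets $E+{\rm supp}\,K_N$ for $N\le N_0$. By Rokhlin's lemma there is a set $B$ of positive measure whose images $T^iB$, $|i|\le n$, are disjoint. The maximal function of $F=\sum_if(i)\un_{T^iB}$ exceeds $1$ on a set of measure at least $\mu(B)\#E>C\|F\|_1$.

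So there is no weak $(1,1)$ maximal inequality on $X$. For a sequence of bounded operators of $L^1(\mu)$ commuting with an ergodic $T$, this implies that the maximal function of some $f\in L^1(\mu)$ is infinite almost everywhere (Sawyer \cite[Corollary 1.1]{Sa}).
\fin

Until the end of Section \ref{preuve} we assume the hypotheses of Theorem \ref{series}, normalized so that $1\le|\theta|\le\Theta$. Put $K(u_k)=\theta(k)/k$ and $K=0$ elsewhere, so that $Hf(x)=\sum_yK(y-x)f(y)$. Put $\sigma=K/|K|$ on the support of $K$, and $U_N=\{u_1,\dots,u_N\}$.

\begin{lemme}\label{erreurs}
Fix $h\in\ZZ$ and let $s$ be uniformly distributed in $U_N$. As $N\to+\infty$,
$$
D_N(s,h):=\sum_{t\in U_N,\ t\ne s}\sigma(t)K(s-t+h)
$$
tends to $0$ in probability. If $h\ne0$, so does $NK(s+h)$.
\end{lemme}
{\bf Proof.} Condition $\CG$ holds in both cases. Let $h\ne0$ and $0<\varepsilon<1$. If $N|K(s+h)|\ge\varepsilon$, then $s+h\in U_M$ with $M=\lceil\Theta N/\varepsilon\rceil$. This happens for at most $r_M(h)=o(N)$ values of $s$, which proves the last assertion.

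Assume $\CR$. At most $N^2$ integers $t$ have $r_N(t)\ne0$, and the sum of $|K|$ over $N^2$ distinct points is at most $\Theta(1+2\log N)$. Hence
$$
\EE|D_N(s,h)|\le\frac1N\sum_{t\ne0}r_N(t)|K(t+h)|
\le\frac{\Theta(1+2\log N)}N\max_{t\ne0}r_N(t)\longrightarrow0 .
$$

Assume now $\CG$ and $\HH$. Fix $M$ and write $K=K'+K''$ with $K'=K\un_{U_M}$. The contribution of $K'$ to $D_N(s,h)$ vanishes unless $s-t$ lies in a fixed finite set of nonzero integers for some $t\in U_N$. By $\CG$ this has probability $o(1)$. By $\HH$ and summation by parts, the Fourier series of $K''$ converges uniformly and is $O(M^{\delta-1})$. Parseval's identity gives
$$
\|K''*(\sigma\un_{U_N})\|_2=O(M^{\delta-1}\sqrt N).
$$
The omitted term $t=s$ has modulus at most $\Theta/M$. So the contribution of $K''$ is $O(M^{\delta-1})$ in quadratic mean, uniformly in $N$. We let $N$, and then $M$, tend to infinity.
\fin

\subsection{Proof of Theorem \ref{series}}\label{preuve}

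{\it Choice of the scales.} Fix a large integer $J$. We choose integers $N_1,\dots,N_J\ge J$ one after the other, and write $V_m=U_{N_m}$. Once $N_1,\dots,N_{m-1}$ are chosen, put
$$
\Pi_m=\prod_{i<m}N_i,\qquad L_m=2\sum_{i<m}\max_{t\in V_i}|t|,\qquad\varepsilon_m=\frac1{J\Pi_m}.
$$
Call $s\in V_m$ {\it good} if
\begin{align}
N_m|K(s+h)|&\le\varepsilon_m\quad\hbox{for }0<|h|\le L_m,\label{b1}\\
|D_{N_m}(s,h)|&\le\varepsilon_m\quad\hbox{for }|h|\le L_m.\label{b2}
\end{align}
By Lemma \ref{erreurs} we can take $N_m$ so large that the proportion of good elements of $V_m$ is at least $1-1/(4J)$. Call $\mathbf s=(s_1,\dots,s_J)\in V_1\times\dots\times V_J$ good if all its coordinates are good. Among the $\Pi=N_1\cdots N_J$ tuples, at least three quarters are good.

On $V_m$ we have $N_m|K|\ge1>\varepsilon_m$. So by (\ref{b1}) a good element of $V_m$ is at distance more than $L_m$ from the rest of $V_m$. Consequently, if $\mathbf s$ is good and $t_i\in V_i$ for $i\le m$, then
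\begin{equation}\label{inj}
t_m\ne s_m\quad\Longrightarrow\quad\sum_{i\le m}(s_i-t_i)\ne0 .
\end{equation}
In particular the points $x(\mathbf s)=-(s_1+\dots+s_J)$, with $\mathbf s$ good, are distinct.

\medskip
{\it The function.} Let $\delta_y$ be the unit mass at $y$. We take $f=f_1+\dots+f_J$, where
$$
f_j=N_j\sum_{\mathbf t}\Big(\prod_{i\ne j}\sigma(t_i)\Big)\,\delta_{-\sum_{i\ne j}t_i}
$$
and $\mathbf t=(t_i)_{i\ne j}$ runs through $\prod_{i\ne j}V_i$. Then $\|f\|_1\le J\Pi$. For a good $\mathbf s$ we evaluate
\begin{equation}\label{dev}
Hf_j(x(\mathbf s))=N_j\sum_{\mathbf t}\Big(\prod_{i\ne j}\sigma(t_i)\Big)\,K\Big(s_j+\sum_{i\ne j}(s_i-t_i)\Big).
\end{equation}
The term in which $t_i=s_i$ for all $i\ne j$ equals
$$
N_j|K(s_j)|\prod_{i=1}^J\sigma(s_i).
$$
Its argument does not depend on $j$. We sort the other terms according to the largest index $m\neq j$ with $t_m\ne s_m$.

There are at most $\Pi_j$ terms with $m<j$. In each of them $K$ is evaluated at $s_j+h$ with $|h|\le L_j$, and $h\ne0$ by (\ref{inj}). By (\ref{b1}) they contribute at most $\Pi_j\varepsilon_j=1/J$ in all.

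Now fix $m>j$, and fix the $t_i$ with $i<m$, $i\ne j$, which can be done in $\Pi_m/N_j$ ways. The integer $h=s_j+\sum_{i<m,\,i\ne j}(s_i-t_i)$ satisfies $|h|\le L_m$. The sum over $t_m\ne s_m$ of the corresponding terms of (\ref{dev}) has modulus $N_j|D_{N_m}(s_m,h)|$. By (\ref{b2}) this value of $m$ contributes at most $\Pi_m\varepsilon_m=1/J$.

Thus the other terms of (\ref{dev}) add up to at most $1$ in modulus. Writing $s_j=u_{k_j}$ and summing over $j$, we obtain, for every good $\mathbf s$,
\begin{equation}\label{mino}
|Hf(x(\mathbf s))|\ge\sum_{j=1}^J\frac{N_j}{k_j}-J .
\end{equation}

{\it Conclusion.} Let $\mathbf s$ be uniform in $V_1\times\dots\times V_J$. The variables $Y_j=\min(N_j/k_j,J)$ are independent. Since $N_j\ge J$ and $\PP(Y_j>\lambda)\le1/\lambda$,
$$
\EE Y_j\ge\sum_{N_j/J\le k\le N_j}\frac1k\ge\log\frac J2,
\qquad
\EE Y_j^2=\int_0^J2\lambda\,\PP(Y_j>\lambda)\,d\lambda\le2J .
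$$
The variance of $\sum_jY_j$ is therefore at most $2J^2$. By Chebyshev's inequality, $\sum_jY_j\ge J\log(J/2)-3J$ with probability at least $7/9$. As $7/9-1/4>1/2$, inequality (\ref{mino}) gives
$$
\#\{x\in\ZZ\ ;\ |Hf(x)|\ge J(\log J-5)\}\ge\frac\Pi2\ge\frac{\|f\|_1}{2J}.
$$
Any weak type constant for $H$ would be at least $(\log J-5)/2$, and $J$ is arbitrary.

Finally, for $f$ finitely supported and $x\in\ZZ$, the partial sums of the series $Hf(x)$ are eventually equal to $Hf(x)$. Their supremum is therefore not of weak type $(1,1)$, and Lemma \ref{transfert} applies.
\fin

\subsection{Proof of Corollary \ref{radon}}

{\it Polynomials.} Write $P(x)=a(x-x_0)^d+O(|x|^{d-2})$. Suppose $P(m)=P(n)$ with $m\ne n$ and $|n|$ large. Since $P$ is strictly monotone near $+\infty$ and near $-\infty$, $m$ and $n$ have opposite signs, and then $m+n=2x_0+O(1/|n|)$. If this happens infinitely often, $b=2x_0$ is an integer and $P(b-x)=P(x)$. In that case the coefficients $1/n$ and $1/(b-n)$ add up to $O(n^{-2})$, so the kernel is summable.

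Otherwise, for some $n_0$, the values $P(n)$ with $|n|>n_0$ are distinct. List them as $u_1,u_2,\dots$ by increasing $|n|$, and put $\theta(k)=k/n$ when $u_k=P(n)$. Then $|\theta|$ is bounded above and below, and $H_P-H$ is bounded on $\ell^1$. If $P(m)-P(n)=t\ne0$, then $m-n$ divides $t$, and each value of $m-n$ leaves at most $d-1$ choices for $n$. Only $t=O(N^d)$ can occur in $r_N$, so the divisor bound gives
\begin{equation}\label{div}
\max_{t\ne0}r_N(t)=O(N^{1/2}).
\end{equation}
By Theorem \ref{series}, $H_P$ is not of weak type $(1,1)$. We conclude with Lemma \ref{transfert}, applied to the symmetric partial sums.

\medskip
{\it The sequence ${\rm sgn}(n)\lfloor|n|^c\rfloor$.} Its values are distinct and we list them in the same way. It remains to check $\CR$. Let $\eta>0$ be small in terms of $c$, and let $\epsilon=\pm1$. It suffices to show that, uniformly in $t$, the inequality
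$$
|m^c-\epsilon n^c-t|\le2,\qquad1\le m,n\le N,\quad m\ne n\hbox{ if }\epsilon=1,
$$
has $O(N^{1-\eta})$ solutions. Each of $m,n$ determines the other up to $O(1)$ choices, so we may assume $m,n\ge N^{1-\eta}$.

Suppose $|t|<N^{c-1/2}$. Then $\epsilon=1$ and $i=|m-n|\le N^{1/2+O(\eta)}$. In our range the derivative of $(x+i)^c-x^c$ is at least $iN^{c-2-O(\eta)}$. So each $i$ gives $O(1+N^{2-c+O(\eta)}/i)$ solutions, and the total is $O(N^{1-\eta})$.

Suppose $N^{c-1/2}\le|t|\le3N^c$, and put $g(x)=(t+\epsilon x^c)^{1/c}$. For a solution, $g(n)$ is within $\Delta=O(N^{(1-c)(1-\eta)})$ of the integer $m$. We have $|g''(x)|=(c-1)|t|x^{c-2}g(x)^{1-2c}$. The range of $n$ splits into $O(\log N)$ intervals, on each of which $|g''|\asymp\lambda$ for some $\lambda$ between $N^{-3/2-O(\eta)}$ and $N^{-1+O(\eta)}$. On such an interval van der Corput's estimate \cite[Theorem 2.2]{GK} reads
$$
\sum_ne(hg(n))=O\big(N(h\lambda)^{1/2}+(h\lambda)^{-1/2}\big),\qquad h\ge1 .
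$$
By the Erd\H os--Tur\'an inequality with $h\le\lambda^{-1/3}$, the interval contains $O(\Delta N+\lambda^{1/3}N+\lambda^{-1/2})$ solutions. The total is again $O(N^{1-\eta})$.
\fin

\subsection{Discussion about the hypotheses}

Some sparseness is necessary in Theorem \ref{series}, by Cotlar's theorem. The primes satisfy $\CG$ but just miss $\CR$, so we cover them only for weights satisfying $\HH$.

Under $\HH$ the failure is confined to the endpoint: for any $u$, $(H_Nf)$ converges almost everywhere when $f\in L\log L$. Indeed, let $0<\eta<(1-\delta)/3$. For $2^j\le k<2^{j+1}$ replace $f$ by $f\un_{\{|f|\le2^{\eta j}\}}$; the discarded terms have summable $L^1$ norms. Cut this range of $k$ into $O(2^{2\eta j})$ intervals of length at most $2^{(1-2\eta)j}$. Any partial sum inside one interval is $O(2^{-\eta j})$ uniformly. By the spectral theorem the sum over one interval has $L^2$ norm $O(2^{(\delta-1+\eta)j})$, and these norms are summable.

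For polynomials the proof is quantitative. By (\ref{div}), each quantity in Lemma \ref{erreurs} exceeds $\varepsilon$ with probability $O(\varepsilon^{-1}N^{-1/3})$, uniformly in $h$. So we may take $N_m=J^{A^m}$ with $A$ depending only on $P$, and (\ref{dev}) involves only terms with $|n|\le N_J^2$. Hence, for non-symmetric $P$, the truncation of $H_P$ to $|n|\le N$ has weak type constant at least $c\log\log\log N$ for large $N$, with $c=c(P)>0$.

\section{Periodic and paperfolding weights}

\subsection{Background}

We use the classical bound for incomplete Gauss sums without logarithmic factor \cite{HL,FJK}. For coprime $a$ and $q\ge1$, real $\beta$ and any interval of integers $I$,
\begin{equation}\label{gauss}
\Big|\sum_{k\in I}e\Big(\frac aqk^2+\beta k\Big)\Big|\le C\Big(\frac{\#I}{\sqrt q}+\sqrt q\Big),
\end{equation}
with $C$ absolute. The next proposition is a form, for sharp cutoffs, of Hecke's bound for cusp forms. Uniform bounds of this kind for smoothed theta sums with certain rational parameters are due to Cellarosi and Osman \cite{CO}.

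\subsection{A condition giving $\HH$ with exponent $1/2$}

\begin{prop}\label{cusp}
Let $\theta$ be periodic and $u_k=k^2$. If $G_\theta(r)=0$ for all rational $r$, then $S_N(\theta,u)=O(\sqrt N)$.
\end{prop}
{\bf Proof.} Let $Q$ be a period of $\theta$. Constants may depend on $\theta$, and we may sum over $0\le k<N$. Given $\alpha$, Dirichlet's theorem provides coprime $a,q$ with
$$
1\le q\le16QN,\qquad\alpha=\frac aq+\eta,\qquad|\eta|\le\frac1{16NM},\quad\hbox{where }M=Qq .
$$
The sequence $c(k)=\theta(k)e(ak^2/q)$ has period $M$ and mean $G_\theta(a/q)=0$. So
$$
c(k)=\sum_b\hat c(b)e(bk/M),\qquad-M/2<b\le M/2,\quad b\ne0 .
$$
Expand $\theta$ in additive characters modulo $Q$ and apply (\ref{gauss}). We find that $\hat c(b)=O(q^{-1/2})$, and that the sums of $c$ over intervals of length at most $M$ are $O(\sqrt q)$.

Fix $b$. Put $E_k=e(\eta k^2+bk/M)$, $t_k=b/M+\eta(2k+1)$ and $w(t)=1/(e(t)-1)$. Then $E_k=w(t_k)(E_{k+1}-E_k)$. For $0\le k<N$ the sequence $t_k$ is monotone and stays within $1/(8M)$ of $b/M$. On that interval $w'=O(M^2/b^2)$. Summation by parts, as in the Kusmin--Landau inequality, gives
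$$
\sum_{0\le k<N}E_k=w(b/M)(E_N-E_0)+O(M/b^2).
$$
Multiplying by $\hat c(b)$ and summing over $b$, we get
$$
\sum_{0\le k<N}\theta(k)e(\alpha k^2)=e(\eta N^2)\Gamma(N)-\Gamma(0)+O(\sqrt q),
$$
where $\Gamma(k)=\sum_b\hat c(b)w(b/M)e(bk/M)$. The sequence $\Gamma$ has period $M$ and mean zero, and $\Gamma(k+1)-\Gamma(k)=c(k)$. Any two of its values differ by $O(\sqrt q)$, hence $\Gamma=O(\sqrt q)$. Since $q\le16QN$, the proposition follows.
\fin

If $\theta$ is odd, so is $\theta(k)e(rk^2)$, and the hypothesis of Proposition \ref{cusp} is satisfied.

\subsection{Proof of Theorem \ref{pliage}}

The following is Kolmogorov's truncation argument. Christ \cite{Ch} used exact square-root bounds in a similar way.

\begin{prop}\label{tronc}
Let $\theta$ and $u$ satisfy $S_N(\theta,u)\le C\sqrt N$. Then for $f\in L^1(\mu)$ and $(N_j)$ lacunary, the series $\sum_N|A_Nf|^2/N$ and $\sum_j|A_{N_j}f|^2$ converge almost everywhere.
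\end{prop}
{\bf Proof.} Put $f_N=f\un_{\{|f|\le N\}}$. Since $\sum_k\mu\{|f|>k\}<\infty$, for almost every $x$ we have $|f(T^{u_k}x)|\le k$ for all large $k$. For such $x$, $A_Nf(x)=A_Nf_N(x)$ for all large $N$. By the spectral theorem
$$
\|A_Nf_N\|_2^2\le\frac{C^2}N\int_{\{|f|\le N\}}|f|^2\,d\mu .
$$
For $y>0$, both $\sum_{N\ge y}N^{-2}$ and $\sum_{N_j\ge y}N_j^{-1}$ are $O(1/y)$. So $\sum_N\|A_Nf_N\|_2^2/N$ and $\sum_j\|A_{N_j}f_{N_j}\|_2^2$ are $O(\|f\|_1)$.
\fin

Let $\chi$ be the non-principal character modulo $4$, which is odd. For the paperfolding sequence,
$$
\sum_{k=1}^N\theta(k)e(\alpha k^2)=\sum_{2^j\le N}\ \sum_{1\le m\le N/2^j}\chi(m)e(4^j\alpha m^2).
$$
By Proposition \ref{cusp} the inner sum is $O(\sqrt{N/2^j})$, uniformly in $\alpha$. Thus $S_N(\theta,u)=O(\sqrt N)$, and Proposition \ref{tronc} gives the rest of Theorem \ref{pliage}.
\fin

\section{The other periodic weights along the squares}

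In this section $A_N$ acts on functions on $\ZZ$, with $u_k=k^2$. We write $\EE$ for the mean of a periodic function and $\PP$ for the density of a periodic set. Functions with pairwise coprime periods are independent. For periodic $g$, let $\Lambda g(x)$ be the mean over $k$ of $g(x+k^2)$.

\subsection{Thickened sets of quadratic residues}

The set and the function in the next lemma are those of Buczolich and Mauldin \cite{BM} (see also \cite{LV}). We shall assemble them by a binary recursion instead of their double induction.

\begin{lemme}\label{bloc}
Let $\gamma\le1/8$ be a power of $1/2$ and put $\beta=1-\gamma-\gamma^2$. Let $Q,L\ge1$ be integers and $\varepsilon>0$. There are an integer $q$ prime to $Q$, a $q$-periodic set $Z$ and a $q$-periodic function $\psi\ge0$ such that
$$
\EE\psi=\gamma,\qquad\gamma-\gamma^2\le\PP(Z)\le\gamma,\qquad\Lambda\psi\ge\un_Z .
$$
Moreover, for $x$ outside a $q$-periodic set of density at most $\varepsilon$,
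\begin{equation}\label{bon}
\Lambda\un_{Z^c}(x)\ge\beta,\qquad\psi=0\hbox{ on }[x,x+L],\qquad\un_Z\hbox{ is constant on }[x,x+L].
\end{equation}
\end{lemme}
{\bf Proof.} Fix $\omega$ so large that $\ell=\gamma2^\omega$ is an integer and $2L2^{-\omega}\le\varepsilon/2$. Let $q$ be a product of $\omega$ distinct primes, all larger than a number $y>\max(Q,\ell,2)$ which will tend to infinity. Let $\Sigma$ be the set of integers which are nonzero squares modulo each of these primes. Put
$$
Z=\bigcup_{0\le h<\ell}(h-\Sigma),\qquad\psi=q2^{-\omega}\un_{\{0,\dots,\ell-1\}+q\ZZ}.
$$
Then $\EE\psi=\gamma$. Each element of $\Sigma$ has $2^\omega$ square roots modulo $q$, so $\Lambda\psi\ge1$ on $Z$.

We have $\PP(\Sigma)\le2^{-\omega}$, and $\PP(\Sigma)\to2^{-\omega}$ as $y\to+\infty$. For an odd prime $p\nmid h$, the Legendre symbols of $x(x+h)$ add up to $-1$ over a period. Hence $\PP(\Sigma\cap(\Sigma+h))\to4^{-\omega}$ for $0<h<\ell$. By inclusion and exclusion, $\gamma-\gamma^2/2-o(1)\le\PP(Z)\le\gamma$.

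The set where $\un_Z(x)\ne\un_Z(x+1)$ has density at most $2\PP(\Sigma)$. So the third property in (\ref{bon}) fails with density at most $\varepsilon/2$. The second fails with density at most $(\ell+L)/q=o(1)$. Finally, $\Lambda$ multiplies each non-constant additive character modulo $q$ by a normalized Gauss sum of modulus at most $y^{-1/2}$. So $\EE|\Lambda\un_{Z^c}-\PP(Z^c)|^2\le1/y$. As $\PP(Z^c)\ge\beta+\gamma^2$, the first property fails with density $o(1)$.
\fin

\subsection{Proof of Theorem \ref{periodique}}

Clearly (iii) implies (ii) and (ii) implies (i). By Propositions \ref{cusp} and \ref{tronc}, (i) implies (iii) and (iii) implies (iv). Suppose now that $G=G_\theta(r)\ne0$ for some rational $r$. By Lemma \ref{transfert}, it remains to show that $\sup_j|A_{2^j}f|$ is not of weak type $(1,1)$ on $\ZZ$.

\medskip
{\it Choice of the scales.} Put $g_0(x)=e(rx)$ and let $q_0$ be a common period of $g_0$ and $\theta$. If $g_1,\dots,g_i$ have periods prime to each other and to $q_0$, the Chinese remainder theorem gives
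\begin{equation}\label{crt}
\lim_{N\to+\infty}A_N(g_0g_1\cdots g_i)=G\,g_0\,\Lambda g_1\cdots\Lambda g_i\quad\hbox{uniformly on }\ZZ .
\end{equation}
Take $\gamma$ and $\beta$ as in Lemma \ref{bloc}, and put $D=1/(4\gamma^2)$, $n=2^D-1$, $\varepsilon=2^{-D}/1000$. We choose powers of two $N_0<N_1<\dots<N_n$ and triples $(q_i,Z_i,\psi_i)$, $1\le i\le n$, alternately, beginning with $N_0$. The $i$-th triple is given by Lemma \ref{bloc} with $Q=q_0\cdots q_{i-1}$ and $L=N_{i-1}^2$. Then $N_i$ is taken so large that the error in (\ref{crt}) at $N=N_i$ is at most $\varepsilon$ for all choices
$$
g_j\in\{1,\ \psi_j,\ \un_{Z_j^c}\}\qquad(1\le j\le i).
$$
Call $x$ {\it regular} if it satisfies (\ref{bon}) for all $n$ triples. The other points have density at most $1/1000$.

For a product $F=g_1\cdots g_n$ of such functions and $0\le i\le n$, put
$$
\Lambda_iF=\prod_{j\le i}\Lambda g_j\ \prod_{j>i}g_j .
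$$
This is the action on $F$ of the positive linear operator which applies $\Lambda$ in the first $i$ coordinates of $\prod_{j=1}^n\ZZ/q_j\ZZ$. If $x$ is regular, each $g_j$ with $j>i$ is constant on $[x,x+N_i^2]$, equal to $0$ or $1$. Therefore
\begin{equation}\label{approx}
|A_{N_i}(g_0F)(x)-G\,g_0(x)\,\Lambda_iF(x)|\le\varepsilon .
\end{equation}

{\it The function.} Let $I\subset\{1,\dots,n\}$ be an interval with $2^d-1$ elements. If $d=0$, put $f_I=B_I=1$ and $W_I=0$. If $d\ge1$, let $m$ be the midpoint of $I$, let $I^-$ and $I^+$ be the parts of $I$ below and above $m$, and put
\begin{align*}
f_I&=\psi_m\,f_{I^+}+\un_{Z_m^c}\,f_{I^-},\\
B_I&=\un_{Z_m}B_{I^+}+\beta B_{I^-},\\
W_I&=\un_{Z_m}(W_{I^+}+\beta B_{I^-})+\un_{Z_m^c}W_{I^-}.
\end{align*}
We claim that at regular points, for $I=\{a+1,\dots,b\}$,
\begin{equation}\label{rec}
\Lambda f_I\ge B_I\qquad\hbox{and}\qquad\max_{a\le i\le b}\Lambda_if_I\ge W_I .
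\end{equation}
We argue by induction on $d$. The first inequality follows from $\Lambda\psi_m\ge\un_{Z_m}$ and $\Lambda\un_{Z_m^c}\ge\beta$. For the second, if $x\in Z_m$ and $m\le i\le b$, then at $x$
$$
\Lambda_if_I=\Lambda\psi_m\,\Lambda_if_{I^+}+\Lambda\un_{Z_m^c}\,\Lambda f_{I^-}\ge\Lambda_if_{I^+}+\beta B_{I^-}.
$$
If $x\notin Z_m$ and $a\le i<m$, then $\Lambda_if_I\ge\Lambda_if_{I^-}$ at $x$. Taking the maximum over $i$ in each case proves (\ref{rec}).

\medskip
{\it Moments.} The functions attached to $m$, to $I^+$ and to $I^-$ are independent. For $d\le D$ we get by induction
$$
\EE f_I\le(1+\gamma^2)^d\le2,\qquad\frac12\le1-2d\gamma^2\le\EE B_I\le1,\qquad\EE B_I^2\le2,
$$
$$
\frac{d\gamma}4\le\EE W_I\le d\gamma,\qquad\EE W_I^2\le d^2\gamma^2+2d\gamma .
$$
Indeed, let $z=\PP(Z_m)$. The first line follows from $\gamma+1-z\le1+\gamma^2$, from $1-2\gamma^2\le z+\beta\le1$, and from $2z+2z\beta+2\beta^2\le2$. For the second line,
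$$
\EE W_I=z\,\EE W_{I^+}+(1-z)\,\EE W_{I^-}+z\beta\,\EE B_{I^-},
$$
where the last term lies between $\gamma/4$ and $\gamma$, and similarly
$$
\EE W_I^2\le z\,\EE W_{I^+}^2+(1-z)\,\EE W_{I^-}^2+2(d-1)\gamma^2+2\gamma .
$$

{\it Conclusion.} Take $I=\{1,\dots,n\}$. Since $D\gamma=1/(4\gamma)\ge2$, we have $\EE W_I^2\le2(D\gamma)^2$, while $\EE W_I\ge D\gamma/4$. By the Cauchy--Schwarz inequality, $W_I\ge D\gamma/8=1/(32\gamma)$ on a set of density at least $1/128$. The function $f_I$ is a sum of $2^D$ products to which (\ref{approx}) applies. Together with (\ref{rec}) this gives
$$
\PP\Big\{\max_{0\le i\le n}|A_{N_i}(g_0f_I)|\ge\frac{|G|}{32\gamma}-1\Big\}\ge\frac1{200},
\qquad\EE|g_0f_I|\le2 .
$$
Restrict $g_0f_I$ to a long interval and let $\gamma$ tend to $0$. This rules out a weak type $(1,1)$ inequality on $\ZZ$.
\fin

\end{document}
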